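# The resolution of the ideal of $n=13$ fat points in $\mathbf P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract:** The conjectured minimal free resolution and Hilbert function of the $m$th symbolic power of the ideal of 13 general points of $\mathbf P^2$ are established for every $m$. The multiplicities may also differ by one, and any number of general simple points may be added. The earlier results of Harbourne and Roé (for infinitely many $m$) and of Evain and others (for all $m$) require the number of points to be a square.

## 1. Introduction

Let $P_1,\dots,P_n$ be general points of $\mathbf P^2$ and let $Z=m_1P_1+\cdots+m_nP_n$. We write $I(Z)\subset R=\mathbf C[\mathbf P^2]$ for the homogeneous ideal of $Z$, $h_Z(t)=\dim I(Z)_t$ for its Hilbert function, and $N=\sum\binom{m_k+1}2$ for the length of $Z$. When $n\ge10$ and all $m_k$ equal $m$, both $h_Z$ and the graded Betti numbers of $I(Z)$ are expected to be those of $N$ general points.

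Harbourne and Roé [HR] confirmed this for infinitely many $m$, for the Hilbert function when $n$ is a square and for the resolution when $n$ is an even square. The Hilbert function was later found for all squares and all $m$ ([Ev], [CM2], [Ro]). By [HHF], this gives the resolution for even squares $n=s^2$ and $m\ge(s-2)/4$. For arbitrary $n\ge 10$ the Hilbert function is known for $m\le42$ [Du], and the resolution for $m\le3$ ([GGR], [Id], [GI]).

OpenAI's recent proof of Nagata's conjecture ([O]; see also [T], [It]) applies to all $n\ge10$, but it determines the initial degree only up to a bounded error. We know of no nonsquare $n\ge10$ for which the literature gives the resolution for all $m$.

Here we obtain it for $n=13$. From [O], as presented in [T] and [It], we take the degeneration to the normal bundle of a cubic, the passage from theta functions to a triangle of monomials, and the compression of that triangle. We add three things:

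- a choice of slope for which the compressed triangle is known exactly, and is irregular along only one edge;
- a treatment of that edge by binomial determinants;
- a rank two version of the degeneration, with a parameter that balances its two summands.

The case of arbitrary $n\ge10$ is not settled here.

## 2. Conjectures and Main Result

We write $x^+=\max\{x,0\}$ and $\{x\}=x-\lfloor x\rfloor$. The first conjecture is a special case of those in [H1] and [Hi], and the second is from [H2] and [HHF].

**Conjecture 2.1:** *If $n\ge10$ and the $m_k$ are equal, then $h_Z(t)=\big(\binom{t+2}2-N\big)^+$ for all $t\ge0$.*

**Conjecture 2.2:** *Under the same hypotheses, let $\alpha$ be the initial degree of $I(Z)$ and let $\gamma=h_Z(\alpha+1)-3h_Z(\alpha)$. Then the minimal free resolution of $I(Z)$ is*
$$0\to R[-\alpha-2]^{h_Z(\alpha)+\gamma-1}\oplus R[-\alpha-1]^{(-\gamma)^+}\to R[-\alpha-1]^{\gamma^+}\oplus R[-\alpha]^{h_Z(\alpha)}\to I(Z)\to0 .$$

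**Theorem 2.3:** *Let $m_1,\dots,m_{13}$ be positive integers, any two differing by at most 1. Let $n\ge13$, and let*
$$Z=m_1P_1+\cdots+m_{13}P_{13}+P_{14}+\cdots+P_n$$
*be supported at general points. Then $I(Z)$ has the Hilbert function and the resolution displayed above. In particular, Conjectures 2.1 and 2.2 hold for $n=13$ and every $m$.*

The proof reduces to spaces of monomials. Let $V$ be a finite dimensional space of holomorphic functions, scalar or vector valued, on a connected open subset of $\mathbf C^2$. The *rank* of $V$ is the largest rank of the restriction map to $Z$, over all choices of distinct points $P_k$. We say that $V$ has *maximal rank* if this map can be made injective or surjective.

The rank is attained on a dense open set of configurations. It can therefore be computed on any nonempty open subset, in any coordinates and any frame. If a basis of $V_\epsilon$ converges locally uniformly to a basis of $V_0$, then $\operatorname{rank}V_\epsilon\ge\operatorname{rank}V_0$ for small $\epsilon$. For a finite set $S\subset\mathbf Z^2$, we let $V(S)$ be the span of the monomials with exponents in $S$.

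We fix the constants
$$p=\tfrac{13+3\sqrt{13}}2=11.908\ldots,\qquad q=13-p,\qquad \sigma=p-2,\qquad \delta=\sigma-9 .$$
They satisfy $pq=13$ and $\sigma\delta=9$, and hence
$$\frac1p+\frac1q=1,\qquad \frac1\delta-\frac1\sigma=1,\qquad \frac1\delta+\frac1\sigma=\frac{\sqrt{13}}3. \tag{1}$$
Put $M=m_1+\cdots+m_{13}$ and $N_0=\sum_{k\le13}\binom{m_k+1}2$. To a real number $b\ge0$ we attach
$$T(b)=\{(x,t)\in\mathbf Z_{\ge0}^2: x+(p-1)t\le b\},\qquad H=\Big\lfloor\frac b{p-1}\Big\rfloor,\qquad \kappa=b-\frac Mq,$$
and the set $K$ of integers $i$ with $0\le i\le H$ and $\{(i+b)/p\}\le\kappa$.

We will need the following standard consequence of the lattice path method of [GV].

**Lemma 2.4:** *Let $i_1<\dots<i_r$, $j_1<\dots<j_r$ and $u_1\le\dots\le u_r$ be nonnegative integers with $i_s\le j_s\le u_s$ for all $s$. Then the matrix whose $(s,l)$ entry is the coefficient of $Y^{j_l}$ in $Y^{i_s}(Y-1)^{u_s-i_s}$ is nonsingular.*

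**Proof:** After changing signs of rows and columns, the $(s,l)$ entry counts the paths from $(i_s,u_s)$ to $(j_l,j_l)$ with steps $(1,0)$ and $(0,-1)$. Suppose $s<s'$ and $l>l'$. The horizontal range of a path from $s$ to $l$ contains that of a path from $s'$ to $l'$, and the opposite inclusion holds for the vertical ranges. The two paths therefore meet.

By [GV], the determinant is then the number of families of disjoint paths joining $(i_s,u_s)$ to $(j_s,j_s)$ for every $s$. One such family is obtained by going down to $(i_s,j_s)$ and then to the right. ◇

Our first proposition treats a triangle with arbitrary gaps along its short edge.

**Proposition 2.5:** *Let $T'$ be obtained from $T(b)$ by deleting any $A$ of the $H+1$ points with $x=0$.*

*(a) The space $V(T')$ has maximal rank, except possibly when both $0\le\kappa<1/p$ and $0<A<(H+1)/p$.*

*(b) If $0\le\kappa<1$, then $|T(b)|=N_0+|K|$.*

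**Proof:** A general simple point imposes one condition on any nonzero space of scalar functions, so we may assume $n=13$.

Write the monomials as $X^xY^t$, and put $z=1/X$, $w=XY$ and $u_i=\lfloor(i+b)/p\rfloor$. Since $X^xY^t=z^{t-x}w^t$, we have
$$V(T(b))=\bigoplus_{i\in\mathbf Z}z^iw^{i^+}\,\mathbf C[w]_{\le u_i-i^+}. \tag{2}$$
Expand $F\in V(T(b))$ as $\sum_tg_t(z)(w-1)^t$. Then $z^{-l_t}g_t$ is a polynomial, where $l_t=\lceil pt-b\rceil$.

Place $P_k$ at $(z,w)=(k\epsilon,1)$. For $\epsilon\neq0$, $F$ vanishes on $Z$ exactly when each $z^{-l_t}g_t$ is divisible by $\prod_k(z-k\epsilon)^{(m_k-t)^+}$. This product has degree $(M-13t)^+$, because the $m_k$ differ by at most 1. Taking remainders gives a linear map $\phi_\epsilon:V(T(b))\to\mathbf C^{N_0}$ which depends polynomially on $\epsilon$.

The map $\phi_0$ records the coefficients of $z^i(w-1)^t$ with $l_t\le i<l_t+M-13t$. These inequalities say that $t\le u_i$ and $t<c_i$, where $c_i=\lceil(M-b-i)/q\rceil$. Thus $\phi_0$ respects the decomposition (2), and its kernel on the $i$th summand is
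$$z^iw^{i^+}(w-1)^{c_i^+}\,\mathbf C[w]_{\le u_i-i^+-c_i^+}. \tag{3}$$
The first identity in (1) gives, as for complementary Beatty sequences,
$$u_i-i-c_i=\big\lfloor\kappa-\{(i+b)/p\}\big\rfloor. \tag{4}$$

If $\kappa<0$, then (3) and (4) show that $\phi_0$ is injective, and (a) follows.

If $\kappa\ge0$, then $\phi_0$ is surjective. This is clear on the summands with $i\le0$ or $c_i\le0$. Every other summand has dimension $u_i-i+1\ge c_i$ by (4), so its first $c_i$ Taylor coefficients at $w=1$ can be prescribed. If $\kappa\ge1$, we apply this with $b-1$ in place of $b$, and (a) follows from the inclusion $X\cdot V(T(b-1))\subset V(T')$.

From now on assume $0\le\kappa<1$. The condition $i\le u_i$ is equivalent to $i\le H$. Hence (3) and (4) show that $\ker\phi_0$ has the basis
$$f_i=z^iw^i(w-1)^{u_i-i},\qquad i\in K .$$
This proves (b).

The space $V(T(b))$ is stable under translations of $X$ and $Y$. Its subspace $V(T')$ is defined by a condition $F(0,Y)\in U$, where $U$ has codimension $A$ in $\mathbf C[Y]_{\le H}$. As $c\to\infty$, the translate of $U$ by $Y\mapsto Y+c$ tends to a translation invariant subspace, which can only be $\mathbf C[Y]_{\le H-A}$. (A similar limit underlies the transversality lemma of [CM1].) After also translating $X$, it suffices to prove that
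$$\{F\in V(T(b)):\deg F(1,Y)\le H-A\}$$
has maximal rank.

Since $\phi_0$ is surjective, $\ker\phi_\epsilon$ tends to $\ker\phi_0$. So it is enough to show that the coefficients of $Y^{H-A+1},\dots,Y^H$ in the polynomials
$$f_i|_{X=1}=Y^i(Y-1)^{u_i-i},\qquad i\in K,$$
form a matrix of rank $r=\min\{|K|,A\}$. We may assume $r>0$.

Suppose first that $\kappa\ge1/p$. For each integer $u$ with $u_0<u\le H$, the index $i=\lceil pu-b\rceil$ lies in $K$ and has $u_i=u$. Let $i_1<\dots<i_r$ be the $r$ largest elements of $K$, and put $j_s=H-r+s$. Clearly $i_s\le j_s$. We also have $j_s\le u_{i_s}$. This is trivial if $j_s\le u_0$, and otherwise at least $H-j_s+1=r-s+1$ elements $i$ of $K$ have $u_i\ge j_s$. Lemma 2.4 now gives a nonzero minor of size $r$.

Suppose finally that $\kappa<1/p$ and $A\ge(H+1)/p$. Then the degrees $u_i$, $i\in K$, are distinct. For $i\in K$ we have $(p-1)H\le b<pu_i+1$, so
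$$H-u_i<(H+1)/p\le A .$$
Every leading coefficient therefore occurs in the matrix, and the matrix has rank $|K|$. ◇

The triangles produced by the cubic have a different shape. For $b\ge0$ and $0\le\theta\le1$ put
$$S(b,\theta)=\{(i,j)\in\mathbf Z^2:\ j\ge0,\ \ \sigma j-b\le i<\delta(j+\theta-b/\sigma)\}.$$

**Proposition 2.6:** *(a) Suppose that $\theta\le1-2/\sigma$, or $H\le10$, or $\kappa\notin[0,1/p)$. Then $V(S(b,\theta))$ has maximal rank. This remains true if we delete a point with $i=0$ or, when $\theta=0$, add one point $(0,j)$ with $j\ge0$.*

*(b) If $\theta<2/\sigma$, $H\ge11$ and $0\le\kappa<6/p$, then $|S(b,\theta)|<N_0$.*

**Proof:** Put $y_i=(i+b)/\sigma$. By the second identity in (1), column $i$ of $S(b,\theta)$ consists of the integers $j\ge0$ with $y_i+i-\theta<j\le y_i$. It therefore has
$$h_i=\big(\min\{\lfloor y_i\rfloor+1,\ e_i-i\}\big)^+$$
points, where $e_i=1$ if $\{y_i\}<\theta$ and $e_i=0$ otherwise.

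The monomials $z^iw^j$ in this column span $z^iw^s\mathbf C[w]_{<h_i}$ for some $s\ge0$. Under the substitution $w=1+\epsilon v$, this space tends to $z^i\mathbf C[v]_{<h_i}$. Now put $X=1/z$ and $Y=v/z$, so that $z^iv^t=X^xY^t$ with $x=-i-t$. The condition $t<h_i$ becomes
$$x+(p-1)t\le b\quad\text{and}\quad x\ge1-e_i .$$
Thus $V(S(b,\theta))$ degenerates to $V(T')$, where $T'$ is $T(b)$ with those points $(0,t)$ deleted for which
$$\{(b-t)/\sigma\}\ge\theta. \tag{5}$$
The modifications allowed in (a) only delete or add the point $(0,0)$ of $T'$.

(a) The exceptional case of Proposition 2.5 requires $H\ge11$ and $0\le\kappa<1/p$. So we may assume $H\ge11$ and $\theta\le1-2/\sigma$. Ten consecutive values of $t$ give points $(b-t)/\sigma$ of $\mathbf R/\mathbf Z$ with all gaps at most $1/\sigma$, so at least two of them satisfy (5). Hence
$$A\ge2\lfloor(H+1)/10\rfloor\ge(H+1)/p .$$
Deleting $(0,0)$ only increases $A$, and adding it when $\theta=0$ leaves $A=H$. In each case Proposition 2.5(a) applies.

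(b) Put $\nu=H+1$. By Proposition 2.5(b), $|S(b,\theta)|=N_0+|K|-A$. We must therefore show that $\nu-A<\nu-|K|$.

Eleven consecutive values of $i$ give points $(i+b)/p$ of $\mathbf R/\mathbf Z$ at mutual distances at least $1/p$, so at most six of these values lie in $K$. Similarly, at most two out of nine consecutive values of $t$ fail (5). For $12\le\nu\le18$ this gives $\nu-A\le4<5\le\nu-|K|$. For $\nu\ge19$ it gives
$$\nu-A\le\frac{2(\nu+7)}9<\frac{5(\nu-6)}{11}\le\nu-|K|. \qquad ◇$$

**Proof of Theorem 2.3:** Let $\Omega$ be the cotangent bundle of $\mathbf P^2$. We will show that $H^0(E)\to H^0(E|_Z)$ has maximal rank for $E=\mathcal O(d)$, $d\ge0$, and for $E=\Omega(d+1)$, $d\ge1$.

This suffices. The first case gives the Hilbert function, so $I(Z)$ is $(\alpha+1)$-regular. By the Euler sequence, the kernel of $I(Z)_\alpha\otimes R_1\to I(Z)_{\alpha+1}$ is $H^0(\mathcal I_Z\otimes\Omega(\alpha+1))$. By the second case its dimension is $(\alpha(\alpha+2)-2N)^+=(-\gamma)^+$. There are thus $(-\gamma)^+$ syzygies and $\gamma^+$ generators in degree $\alpha+1$. By regularity there are no later generators, and the remaining syzygies have degree $\alpha+2$. Their number is fixed by the fact that $I(Z)$ has rank one.

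*Step 1: passage to a cubic.* Let $C=\{G=0\}$ be a smooth cubic, and let $W_j$ be the image of $H^0(E(-3j))$ in $H^0(E(-3j)|_C)$. Lifting bases of the $W_j$ and multiplying by $G^j$ gives a basis of $H^0(E)$.

Near a point of $C$, choose frames for $\mathcal O(1)$ and $E$, and coordinates $(z,G)$. Substitute $G=\epsilon w$ and divide the basis elements coming from $W_j$ by $\epsilon^j$. They converge to a basis of
$$W=\bigoplus_jw^jW_j .$$
It is therefore enough to find one cubic for which $W$ has maximal rank.

We take $C=\mathbf C^*/\tau^{\mathbf Z}$ with $\tau>0$ small. We embed it by the line bundle of degree 3 whose sections satisfy $f(\tau z)=\tau^{-\sigma/3}z^{-3}f(z)$.

Consider more generally the equation
$$f(\tau z)=\eta\,\tau^\beta z^{-s}f(z),\qquad |\eta|=1,\quad s>0. \tag{6}$$
For $f=\sum c_iz^i$ it reads $c_{i+s}=\eta^{-1}\tau^{i-\beta}c_i$. The solutions thus have a basis with one series for each class of exponents modulo $s$. Along a class, the powers of $\tau$ in the coefficients form a strictly convex sequence of quadratic growth. If the class does not contain $\beta$, this sequence has a unique minimum, at the exponent $i\in(\beta,\beta+s)$. The series, normalized by $c_i=1$, then tends to $z^i$ locally uniformly on $\mathbf C^*$ as $\tau\to0$.

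*Step 2: the Hilbert function.* Let $E=\mathcal O(d)$, and put $a=d/3$ and $k=a-j$. For $k>0$, $W_j$ is the solution space of (6) with $\eta=1$, $s=9k$ and $\beta=-\sigma k$, which is irrational. For $k=0$ it consists of the constants.

As $\tau\to0$, the space $W$ therefore tends to the monomial space of $S(\sigma a,0)$, with the point $(0,a)$ added if $a$ is an integer. This space has maximal rank by Proposition 2.6(a).

*Step 3: the cotangent bundle.* Let $E=\Omega(d+1)$, and now put $a=(2d-1)/6$ and $k=a-j$. Then $\det E(-3j)=\mathcal O(6k)$, and only the $j$ with $k>0$ contribute to $W$. Put
$$\widetilde W=\bigoplus_{0\le j<a}w^jH^0(E(-3j)|_C).$$
Since $H^1(\Omega(l))=0$ for $l\ne0$, we have $W=\widetilde W$ unless $d\equiv2\pmod3$. In that case the last summand $W_j$ is a hyperplane in the 9-dimensional space $H^0(\Omega(3)|_C)$.

The bundle $\Omega|_C$ is stable. Indeed, the dual of $\Omega(1)|_C$ has degree 3 and is globally generated. It has no trivial quotient, because $H^0(\Omega(1)|_C)=0$. Its quotient line bundles therefore have degree at least 2.

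Consider (6) for series $f=f_0(z)+z^{1/2}f_1(z)$ with exponents in $\frac12\mathbf Z$, where
$$\eta=\sqrt{-1},\qquad s=9k\in\tfrac12+\mathbf Z,\qquad \beta=\tfrac14-\sigma k .$$
In terms of $f_0$ and $f_1$ it reads
$$f_0(\tau z)=\eta\tau^\beta z^{1/2-s}f_1(z),\qquad f_1(\tau z)=\eta\tau^{\beta-1/2}z^{-1/2-s}f_0(z).$$
These equations define a rank two bundle on $C$. It is the direct image of a line bundle of odd degree on an étale double cover, so it is stable. Its determinant has multiplier $\tau^{-2\sigma k}z^{-18k}$, and so equals $\mathcal O_C(6k)$.

By [At], a stable rank two bundle of odd degree on $C$ is determined by its determinant. We may thus identify this bundle with $E|_C$ for $j=0$, and hence with $E(-3j)|_C$ for all $j$. In this way $\widetilde W$ becomes a space of $\mathbf C^2$-valued functions on $(\mathbf C^*)^2$.

Let $\omega_0=-3/(4\sqrt{13})$ and let $\omega\in[\omega_0,1/4]$. We change frame, replacing $(f_0,f_1)$ by $(f_0,\tau^\omega zf_1)$. Along a class modulo $s$ the exponents are alternately integral and nonintegral. In passing from $i$ to $i+s$, the power of $\tau$ now increases by $i-\beta+\omega$ if $i$ is integral, and by $i-\beta-\omega$ if not. These increments are strictly increasing, since $s\ge3/2>2|\omega|$.

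Call $\omega$ *critical* if some increment is zero. For noncritical $\omega$, each normalized series tends to a single monomial in a single component. Hence $\widetilde W$ tends to $V(S_1)\oplus V(S_2)$, where row $j$ of each set is given by
$$S_1:\ \ \tfrac14-\omega-\sigma k\le i<\tfrac14+\omega-\delta k,\qquad S_2:\ \ \tfrac34+\omega-\sigma k\le i<\tfrac34-\omega-\delta k .$$
These intervals are empty for $k<0$. By (1), $S_l=S(b_l,\theta_l)$ with
$$b_1=\sigma a-\tfrac14+\omega,\qquad b_2=\sigma a-\tfrac34-\omega,\qquad \theta_1=\tfrac14+\tfrac{\sqrt{13}}3\omega,\qquad \theta_2=1-\theta_1 .$$
We write $H_l$ and $\kappa_l$ for the quantities attached to $b_l$.

*Step 4: the choice of $\omega$.* The critical values are those congruent modulo 1 to some $\frac14-\sigma k$ or $\sigma k-\frac34$. Comparing coefficients of $\sqrt{13}$ shows that these numbers are pairwise incongruent, and that $\omega_0$ and $1/4$ are not critical. So as $\omega$ increases, points pass from $S_2$ to $S_1$ one at a time.

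At $\omega_0$ we have $\theta_1=0$, $\theta_2=1$ and $b_1-1<b_2$, so (5) gives $|S_1|\le|S_2|$. At $\omega=1/4$ the rows have $9k+\frac12$ and $9k-\frac12$ points, so $|S_1|>|S_2|$.

We take $\omega=\omega_0$ if $|S_1|\ge N$ there, and $\omega=1/4$ if $|S_1|<N$ there. Otherwise we take a noncritical $\omega$ with $|S_1|=N$. In every case:

(i) if $|S_1|+|S_2|\le2N$, then $|S_1|\le N$ and $|S_2|\le N$;

(ii) if $|S_1|+|S_2|>2N$, then $|S_1|\ge N$ and $|S_2|>N$;

(iii) either $\omega=1/4$ or $|S_1|\ge N$.

Proposition 2.6(a) applies to $S_1$, since $\theta_1<0.56<1-2/\sigma$. Suppose it did not apply to $S_2$. Then $\theta_1<2/\sigma$, $H_2\ge11$ and $0\le\kappa_2<1/p$. The first inequality means $\omega<1-15/(4\sqrt{13})<0$, so
$$0<b_1-b_2=\frac12+2\omega<\frac52-\frac{15}{2\sqrt{13}}=\frac5p .$$
Hence $H_1\ge11$ and $0\le\kappa_1<6/p$. Proposition 2.6(b) gives $|S_1|<N_0\le N$, contradicting (iii).

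Thus both $V(S_l)$ have maximal rank. By (i) and (ii), so does $\widetilde W$ for small $\tau$. This gives maximal rank for $W$, unless $d\equiv2\pmod3$ and we are in case (ii).

*Step 5: the remaining case.* Here the last row is $J=a-\frac12$, and $(0,J)\in S_2$. Since $|S_2|>N$, Proposition 2.6(a) shows that restriction to $Z$ remains surjective when this point is deleted. Fix $\tau$ so small that, for general $Z$, restriction remains surjective when the corresponding basis element of $\widetilde W$ is omitted.

Let $\mathcal U$ be the set of configurations in $(\mathbf C^*)^2$ for which restriction of $\widetilde W$ to $Z$ is surjective. Let $B\subset H^0(\Omega(3)|_C)$ be spanned by the coefficients of $w^J$ in all elements of $\widetilde W$ that vanish on some $Z$ from $\mathcal U$. By the choice of $\tau$, we have $B\ne0$.

Regard the elements of $\widetilde W$ as functions $F$ of $z^{1/2}$ and $w$, and let $\zeta$ be a primitive ninth root of unity. All $k$ now lie in $\frac12+\mathbf Z$. It follows from (6) that the two operations
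$$z^{1/2}\mapsto\zeta z^{1/2},\qquad F(z,w)\mapsto z^aF(\tau^{1/9}z,\,w/z)$$
preserve $\widetilde W$. They carry the vanishing conditions of one configuration to those of another, so they preserve $\mathcal U$ and $B$.

On $H^0(\Omega(3)|_C)$, the first operation has the nine basic series as eigenvectors, with distinct eigenvalues. The second shifts exponents by $1/2$, and so permutes these nine lines cyclically. Therefore $B=H^0(\Omega(3)|_C)$.

In particular $B\not\subset W_J$. So for some configuration in $\mathcal U$, the kernel of restriction on $\widetilde W$ is not contained in the hyperplane $W$. For that configuration, restriction is surjective on $W$ too. ◇

## 3. Figures

Figure 1 places Theorem 2.3 beside the results for uniform multiplicities quoted in the introduction.

| $n$ | Conjecture 2.1 | Conjecture 2.2 |
|---|---|---|
| any $n\ge10$ | $m\le42$ | $m\le3$ |
| odd squares $\ge25$ | all $m$ | $m\le3$ |
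| even squares $s^2\ge16$ | all $m$ | $m\le 3$ or $m\ge(s-2)/4$ |
| **13** | **all $m$** | **all $m$** |

*Figure 1*

The restriction to 13 points comes from (1). The identity $1/\delta-1/\sigma=1$ confines the gaps to one edge, and it determines $\sigma$. The identity $1/p+1/q=1$ gives (4), and it then forces the number of points, $p+q$, to be 13.

Figure 2 shows the data of the proof for $m=7$, $d=26$ and $\omega=-1/15$. In this case there is no room to spare, since $h^0(\Omega(27))=728=2N$. The resulting resolution is $0\to R[-28]^{13}\to R[-26]^{14}\to I(Z)\to0$.

| | $b$ | $\theta$ | $\kappa$ | $H$ | $K$ | deleted $t$ | size |
|---|---|---|---|---|---|---|---|
| $S_1$ | $83.904\ldots$ | $0.169\ldots$ | $0.545\ldots$ | 7 | $0,\dots,5$ | $0,1,2,5,6,7$ | 364 |
| $S_2$ | $83.537\ldots$ | $0.830\ldots$ | $0.179\ldots$ | 7 | $0,1$ | $5$ | 365 |

*Figure 2*

## References

[At] M. F. Atiyah. *Vector bundles over an elliptic curve*, Proc. London Math. Soc. (3) 7 (1957), 414–452.

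[CM1] C. Ciliberto and R. Miranda. *Degenerations of planar linear systems*, J. Reine Angew. Math. 501 (1998), 191–220.

[CM2] C. Ciliberto and R. Miranda. *Nagata's conjecture for a square or nearly-square number of points*, Ric. Mat. 55 (2006), 71–78.

[Du] M. Dumnicki. *Cutting diagram method for systems of plane curves with base points*, Ann. Polon. Math. 90 (2007), 131–143.

[Ev] L. Evain. *Computing limit linear series with infinitesimal methods*, Ann. Inst. Fourier 57 (2007), 1947–1974.

[GGR] A. V. Geramita, D. Gregory and L. Roberts. *Monomial ideals and points in projective space*, J. Pure Appl. Algebra 40 (1986), 33–62.

[GI] A. Gimigliano and M. Idà. *The ideal resolution for generic 3-fat points in $\mathbf P^2$*, J. Pure Appl. Algebra 187 (2004), 99–128.

[GV] I. Gessel and G. Viennot. *Binomial determinants, paths, and hook length formulae*, Adv. Math. 58 (1985), 300–321.

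[H1] B. Harbourne. *The geometry of rational surfaces and Hilbert functions of points in the plane*, Can. Math. Soc. Conf. Proc. 6 (1986), 95–111.

[H2] B. Harbourne. *The ideal generation problem for fat points*, J. Pure Appl. Algebra 145 (2000), 165–182.

[HHF] B. Harbourne, S. Holay and S. Fitchett. *Resolutions of ideals of quasiuniform fat point subschemes of $\mathbf P^2$*, Trans. Amer. Math. Soc. 355 (2003), 593–608.

[HR] B. Harbourne and J. Roé. *Hilbert functions and resolutions for ideals of $n=s^2$ fat points in $\mathbf P^2$*, arXiv:math/0104254.

[Hi] A. Hirschowitz. *Une conjecture pour la cohomologie des diviseurs sur les surfaces rationnelles génériques*, J. Reine Angew. Math. 397 (1989), 208–213.

[Id] M. Idà. *The minimal free resolution for the first infinitesimal neighborhoods of $n$ general points in the plane*, J. Algebra 216 (1999), 741–753.

[It] A. Ito. *Nagata's conjecture and multipoint Seshadri constants via Newton–Okounkov bodies*, arXiv:2612.12634.

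[O] OpenAI. *Nagata's conjecture for plane curves*, preprint (2026), github.com/openai/math.

[Ro] J. Roé. *Maximal rank for schemes of small multiplicity by Évain's differential Horace method*, Trans. Amer. Math. Soc. 366 (2014), 857–874.

[T] J. Tevelev. *On OpenAI's proof of the Nagata conjecture*, arXiv:2610.30050.
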